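\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defe}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\hN}{\widehat{N}}
\newcommand{\uth}{\underline{\theta}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Irr}{Irr}
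\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title{Macdonald expansions for generic character varieties of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We expand the mixed Hodge polynomials of generic character varieties of punctured surfaces in Macdonald functions for Weyl groups. The group is any complex reductive group with connected centre, and the genus is arbitrary. The expansion has the shape predicted for $\GL_N$ by Hausel, Letellier and Rodriguez-Villegas, with Lusztig families of endoscopic Weyl groups in place of partitions. In genus zero we evaluate the term of every one-element family. In type $A$ these are all the terms. The terms of larger families are confined to explicit subspaces, but are not evaluated.
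\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Hausel, Letellier and Rodriguez-Villegas \cite{HRV08,HLRV11} predicted the mixed Hodge polynomials of generic $\GL_N$-character varieties of a genus $g$ surface with $n$ punctures. Their formula is the plethystic logarithm of a sum over partitions
\begin{equation}\label{eq:HLRV}
\sum_\lambda \cH^g_\lambda(z,w)\,\tH_\lambda(\mathbf x_1;z^2,w^2)\cdots \tH_\lambda(\mathbf x_n;z^2,w^2),
\end{equation}
where $\tH_\lambda$ is the modified Macdonald polynomial. The same partition occurs at every puncture, and its coefficient is independent of $n$. They proved the specialisation which counts points. Mellit \cite{Mel20} proved the one which gives Betti numbers, and Schiffmann and Vasserot \cite{SV26} determined the pure part for closed surfaces.

For other reductive groups, Giannini, Kamgarpour, Nam and Whitbread \cite{GKNW} counted the points of generic character varieties with regular semisimple monodromy. They conjectured the Hodge--Tate property, curious hard Lefschetz and $P=W$, and Su \cite{Su26} has now proved all three. They also posed the problem of finding the reductive counterpart of \eqref{eq:HLRV}.

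In this paper we find an expansion of this shape and prove it for every reductive group with connected centre, in every genus. Partitions are replaced by Lusztig families. The line spanned by $\tH_\lambda$ is replaced by an explicit space of class functions whose dimension is the size of the family. A one-element family contributes a product exactly as in \eqref{eq:HLRV}. We compute its coefficient in genus zero, and for the sign character in every genus.

We do not evaluate the terms of the larger families. Outside type $A$, therefore, the result gives the structure of the polynomial and some of its terms, but not a closed formula for all of it.

\subsection{Generic character varieties}
Let $G$ be a connected complex reductive group with centre $Z$, Borel subgroup $B$, maximal torus $T$ of dimension $r$, and Weyl group $W$. Put
\[
\Lambda=X_*(T),\qquad \ft=\Lambda\otimes\C,\qquad \check T=\Hom(\Lambda,\C^\times),\qquad e(\eta)=\exp(-2\pi i\eta)\quad(\eta\in\ft).
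\]
Levi subgroups always contain $T$, and $\mu$ is the M\"obius function of their poset. A \emph{wall} is a subtorus of $T^n$ of the form
\[
T_{L,u}=\Big\{S\in T^n \ \Big|\ \prod_i u_i(S_i)\in [L,L]\Big\},\qquad L \text{ a Levi subgroup},\ u\in W^n .
\]
We write $T_G$ for the wall with $L=G$.

\begin{ass}\label{a:main}
The centre $Z$ is connected and $2g+n\ge3$, with $n\geq1$. The tuple $S\in T_G$ lies on no smaller wall, and each $S_i$ has centraliser $T$.
\end{ass}

These are the hypotheses of \cite{GKNW}. With $C_i$ the class of $S_i$, the character variety is
\[
X=X_G=\Big\{(a,b,c)\in G^{2g}\times\prod C_i\ \Big|\ \prod[a_j,b_j]\prod c_i=1\Big\}/\!\!/G .
\]
Its dimension is $d=(2g-2+n)\dim G+2\dim Z-nr$. For a graded mixed Hodge structure $V$ with weight-graded pieces $\gr_kV^i$, set
\[
[V]=\sum_{i,k}(-1)^i\dim\gr_kV^i\; z^{i-k}w^{i},\qquad q=z^2,\quad t=w^2 .
\]
When a finite group acts, we replace dimensions by characters. Our subject is
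\[
\HH(X)=w^{-d}[H_c^*(X)] .
\]
Since $X$ is Hodge--Tate \cite[Theorem 5.7]{Su26}, this is its mixed Hodge polynomial, written in the variables of \cite{HLRV11}. The point count is the specialisation $zw=1$.

\subsection{Macdonald spaces}
For $\theta\in\check T$, the stabiliser $W_\theta$ is the Weyl group of an endoscopy group, because $Z$ is connected. Lusztig partitions $\Irr(W_\theta)$ into families. Let $\preceq$ be the Kazhdan--Lusztig order on families, normalised so that the trivial character is smallest. Tensoring with $\sgn$ reverses it. Fix any total order $\le$ refining $\preceq$.

Let $R$ be the space of class functions on $W_\theta$ with values in $K=\Q(\!(z)\!)(\!(w^{-1})\!)$. With determinants taken on $\ft$, put
\[
\langle f,f'\rangle=\frac1{|W_\theta|}\sum_{v\in W_\theta}\det(1-qv)\det(t-v)f(v)f'(v).
\]

\begin{defe}
The \emph{Macdonald space} $R_c$ of a family $c$ consists of the $f\in R$ such that
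\[
\det(1-qv)f\in\operatorname{span}\{E\mid E\le c\},\qquad \det(t-v)f\in\operatorname{span}\{E\mid E\ge c\}.
\]
\end{defe}

By Lemma \ref{l:linear}, $R=\bigoplus_cR_c$ and $\dim R_c=|c|$. If $|c|=1$, then $R_c$ has a unique element $\tH_c$ with average $1$. For $\GL_N$ these are the modified Macdonald polynomials \cite{Hai03}.

\subsection{The expansion}\label{s:results}
We first define the analogue of \eqref{eq:HLRV}, for any $g\ge0$ and $n\ge1$. Let $\fB$ be the stack of $G$-local systems on the punctured surface. Let
\[
\fX=\fB\times_{[G/G]^n}[B/B]^n\xrightarrow{\ f\ }T^n
\]
be the stack of local systems with an invariant flag at each puncture, with its eigenvalue map. Deck transformations and Springer theory make $(\Lambda\rtimes W)^n$ act on
\[
N=H_c^*(\fX\times_{T^n}\ft^n).
\]
For $\theta$ of finite order, the completion $\hN_\theta$ of $N$ at the character $(\theta,\dots,\theta)$ carries weights (\S\ref{s:weights}). Define a class function on $W_\theta^n$ by
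\[
\Omega^{g,n}_{G,\theta}=w^{-(2g-2+n)\dim G-nr}\,\sgn^{\boxtimes n}\cdot[\hN_\theta]\ \in R^{\otimes n}.
\]

\begin{thm}\label{t:main}
Suppose $Z$ is connected. Let $\theta\in\check T$ have finite order, $g\ge0$ and $n\ge1$.
\begin{enumerate}
\item[(a)] There is a decomposition indexed by the families of $W_\theta$,
\[
\Omega^{g,n}_{G,\theta}=\sum_c\Omega_c^{g,n},\qquad \Omega^{g,n}_c\in R_c^{\otimes n}.
\]
\item[(b)] Averaging over the last variable sends $\Omega_c^{g,n+1}$ to $\Omega_c^{g,n}$.
\item[(c)] If $|c|=1$, there is $\cH_c^g\in K$, independent of $n$, such that
\[
\Omega_c^{g,n}(v_1,\dots,v_n)=\cH^g_c\,\tH_c(v_1)\cdots\tH_c(v_n).
\]
Moreover $\cH_c^0=1/\langle\tH_c,\tH_c\rangle$.
\item[(d)] If $\theta=1$ and $d_1,\dots,d_r$ are the degrees of $W$, then
\[
\cH^g_{\sgn}=\prod_{j=1}^r\frac{(z-w^{2d_j-1})^{2g}}{(t^{d_j}-1)(t^{d_j-1}-q)} .
\]
\end{enumerate}
\end{thm}

The role of the logarithm is played by M\"obius inversion. As $S$ varies, $H^*_c(X)$ forms a local system which extends to $T_G$ (\S\ref{s:X}). It is thus a module for $\pi_1(T_G)\rtimes W^n$. Let $H_c^*(X)_\theta$ be the generalised eigenspace of $(\theta,\dots,\theta)$, and put
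\[
\HH_\theta(X)=w^{-d}\sgn^{\boxtimes n}\cdot[H_c^*(X)_\theta].
\]
Call $\theta$ \emph{isolated} if $W_\theta$ lies in the Weyl group of no proper Levi subgroup. Choose a set $\Theta$ of finite order representatives for the finitely many isolated elements modulo $Z(\check G)^\circ$. Write $W_{L,\theta}=W_L\cap W_\theta$ and $\mathsf M=(1-q)(t-1)$.

\begin{thm}\label{t:X}
Under Assumption \ref{a:main},
\[
\HH(X)=\sum_{\theta\in\Theta}\Big(\frac{|W|}{|W_\theta|}\Big)^{n-1}\HH_\theta(X)(1,\dots,1),
\]
and, as class functions on $W_\theta^{n-1}$,
\[
\HH_\theta(X)(1,-)=\mathsf M^{\dim Z}\sum_L\mu(L,G)\Ind_{W_{L,\theta}^{n-1}}^{W_\theta^{n-1}}\Omega^{g,n}_{L,\theta}(1,-).
\]
\end{thm}

In type $A$ every family has one element, and the two theorems give a closed formula.

\begin{cor}\label{c:A}
If $G$ has type $A$ and $g=0$, then
\[
\HH(X)=|\pi_0(Z(\check G))|\,\mathsf M^{\dim Z}\sum_L\mu(L,G)\Big(\frac{|W|}{|W_L|}\Big)^{n-1}\sum_{E\in\Irr(W_L)}\frac{\tH_E(1)^n}{\langle\tH_E,\tH_E\rangle}.
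\]
For $\GL_N$ this is the formula conjectured in \cite{HLRV11}, for $g=0$ and regular classes.
\end{cor}

The proof of Theorem \ref{t:main} uses two algebraic structures on the same space. On the side of local systems, convolution respects the two-sided cells of character sheaves, and this makes certain complexes acyclic. On the side of connections, the cohomology is pure. Purity transfers the acyclicity to Koszul complexes built from $N$ itself. Their Euler characteristics remember both degree and weight, and give the two triangularity conditions which define $R_c$.

\begin{rem}
Several ingredients come from earlier work.
\begin{enumerate}
\item[(i)] The definition of $R_c$ is a block form of the usual characterisation of $\tH_\lambda$. Geck and Malle \cite{GM99} studied a one-parameter orthogonalisation along families. Shoji \cite{Sho03} defined two-parameter functions for imprimitive reflection groups using symbols.
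\item[(ii)] Mellit \cite{Mel20} recognised Macdonald polynomials in counts of parabolic bundles from their characterising properties.
\item[(iii)] Character sheaves are related to the homology of character stacks in \cite{BGN19}. Cells appear as ideals for convolution in \cite{BFO12,Lus15}.
\item[(iv)] The lattice and Chern class operators we use are those of global Springer theory \cite{Yun11}. Monodromy in the eigenvalues is also central to \cite{Su26}.
\end{enumerate}
\end{rem}

\subsection{Structure of the text}
In \S\ref{s:prelim} we treat Macdonald spaces and cells. In \S\ref{s:conn} we study the stack of parabolic connections. Theorem \ref{t:main} is proved in \S\ref{s:proof}, and Theorem \ref{t:X} and its corollary in \S\ref{s:X}. Examples are in \S\ref{s:ex}.

Sheaves have complex coefficients. We use mixed Hodge modules on stacks, with their $\infty$-categorical enhancement \cite{Tub25}. For a stack locally of finite type, $H_c^*$ is the colimit over open substacks of finite type.

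\section{Recollections on families and character sheaves}\label{s:prelim}

\subsection{Orthogonalisation}
For $E\in\Irr(W_\theta)$ put $a_E=E/\det(1-qv)$ and $b_E=E/\det(t-v)$. These are dual bases of $R$.

\begin{lem}\label{l:linear}
The space $R$ is the orthogonal direct sum of the $R_c$, and $\dim R_c=|c|$. If $|c|=1$, a generator of $R_c$ has non-zero average.
\end{lem}

\begin{proof}
Let $A_{\le c}$ and $A_{<c}$ be spanned by the $a_E$ with $E\le c$ and $E<c$. Then $R_c=A_{\le c}\cap A_{<c}^\perp$. At $t=1/q$ the Gram matrix of the $a_E$ is $q^{-r}$ times the identity. So the form is non-degenerate on each $A_{\le c}$, which gives the first assertion. If $c=\{E\}$, the generator produced by Gram--Schmidt specialises to $a_E$. The average of $a_E$ is the Molien series of $E$, which is non-zero.
\end{proof}

\subsection{The Springer kernel}\label{s:springer}
The map $G\times^BB\to G\times_{T/W}T$ is proper, small and birational. So the direct image of the constant sheaf is an intersection complex, and is equivariant for the action of $W$ on the factor $T$. Consequently
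\[
\cF:=f_!\C
\]
is a $W^n$-equivariant complex on $T^n$. This defines the action on $N=H_c^*(\ft^n,e^*\cF)$.

Over $1\in T$ the kernel is the Springer sheaf of the unipotent variety. Its sign-isotypic summand is the skyscraper $\C(-\nu)[-2\nu]$ at $1\in G$, where $\nu=\dim G/B$ \cite{BM83}.

\subsection{A theorem of Lusztig}
Let $\theta$ have finite order and let $\cL_\theta=e_!\C\otimes_\Lambda\C_\theta$ be the corresponding local system on $T$. Consider complexes on $G$ which are $(B,\cL_\theta)$-equivariant on both sides. The simple perverse ones are the intersection complexes $\IC_v$ of the cells $BvB$ with $v\in W_\theta$. Under convolution $*^B$ they multiply as the Kazhdan--Lusztig basis of the Hecke algebra of $W_\theta$; see \cite[Chapter 1]{Lus84} or \cite{LY20}.

Let $c(v)$ be the family attached to the two-sided cell of $v$, so that $c(1)=\{\sgn\}$. Then $\IC_v*^B\IC_{v'}$ is a sum of shifts of complexes $\IC_{v''}$ with $c(v'')\preceq c(v)$.

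\subsubsection{}
Let $\Av$ be the direct image along $[G/B]\to[G/G]$, where both quotients are by conjugation. Let $\delta_\theta$ be the pullback of $\cL_\theta$ to $B$, extended by zero. The Springer action gives
\[
\Av(\delta_\theta)=\bigoplus_{E\in\Irr(W_\theta)}E\otimes A_{\theta,E}.
\]

\begin{thm}[Lusztig]\label{t:Lusztig}
Up to shift, every simple summand of $\Av(\IC_v)$ with support $G$ is some $A_{\theta,E}$ with $E\preceq c(v)$. Every $A_{\theta,E}$ occurs for some $v$ with $E\in c(v)$.
\end{thm}

This is the partition of character sheaves by cells \cite[\S16]{Lus85}, together with the fact that the cell of $A_{\theta,E}$ is the family of $E$. The last fact can be read off over a large finite field. There $A_{\theta,E}$ gives the almost character attached to $(\theta,E)$ \cite{Lus90}, whose constituents lie in the family of $E$ \cite[Theorem 4.23]{Lus84}.

\begin{cor}\label{c:ideal}
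Let $\mathcal K$ be a bounded conjugation-equivariant complex on $G$, possibly with infinite-dimensional stalks. On the strongly regular locus, the cohomology sheaves of the $!$-convolution $A_{\theta,E}*\mathcal K$ are local systems. Their simple constituents are restrictions of complexes $A_{\theta,E'}$ with $E'\preceq E$.
\end{cor}

\begin{proof}
Choose $v$ as in the last sentence of the theorem. Up to shift, $A_{\theta,E}*\mathcal K$ is a summand of
\[
\Av(\IC_v)*\mathcal K=\Av\big(\IC_v*^B(\delta_\theta*\mathcal K)\big).
\]
The complex $\delta_\theta*\mathcal K$ is equivariant on both sides. By the Bruhat decomposition, it is a finite iterated extension of shifted complexes $\IC_{v'}$ tensored with vector spaces. So the right side is built in the same way from the $\Av(\IC_{v''})$ with $c(v'')\preceq c(v)$. Now apply the first sentence of the theorem.
\end{proof}

\section{Parabolic connections}\label{s:conn}
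In this section $(g,n)\ne(0,1)$. Fix a smooth projective curve $C$ of genus $g$ with points $p_1,\dots,p_n$. Let $\fM$ be the stack classifying a scalar $\lambda$, a $G$-bundle with a $\lambda$-connection logarithmic at the $p_i$, and Borel reductions at the $p_i$ preserved by the residues. Projecting the residues to $\ft$ gives
\[
\pi\colon\fM\to\mathbb A^1\times\ft^n,\qquad\text{with coordinates }(\lambda,\eta_1,\dots,\eta_n).
\]

\subsection{Purity}

\begin{prop}\label{p:pure}
The complex $\pi_!\C$ is a countable direct sum of constant complexes $V_\sigma$ supported on linear subspaces
\[
A_\sigma=\Big\{\lambda\gamma+\sum u_i(\eta_i)\in[\mathfrak l,\mathfrak l]\Big\},\qquad \gamma\in\Lambda,\ u\in W^n,
\]
where $\mathfrak l$ is the Lie algebra of a Levi subgroup. Each $H^i(V_\sigma)$ is pure of weight $i$.
\end{prop}

\begin{proof}
Choose small regular rational parabolic weights. Take them generic, in the sense that the parabolic degree of any reduction to a Levi subgroup $L$ is killed by no root outside $L$. Then semistable objects are stable, for $G$ and for all its Levi subgroups.

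Objects of $\fM$ are equivariant logarithmic $\lambda$-connections of fixed local type on a Galois cover of $C$ \cite{BS15}. By \cite[Theorem 1]{HZ23}, the stack of logarithmic $\lambda$-connections has a Harder--Narasimhan $\Theta$-stratification, and its semistable objects of fixed degree have a quasi-projective moduli space. Harder--Narasimhan reductions are unique, and forgetting the equivariant structure is an affine morphism. So both statements hold for $\fM$.

A stratum $\fM_\sigma$ classifies objects for a parabolic $P=LU$, with given degree and relative positions, whose $L$-part is stable. Let $\fM^s_\sigma$ be the stack of these $L$-parts. The residue theorem shows that it lies over a subspace $A_\sigma$.

The obstruction to lifting an $L$-part through a graded piece of $U$ lies in a second hypercohomology group. This group is dual to the flat parabolic sections of a semistable object of negative slope, so it vanishes. Hence $\fM_\sigma\to\fM_\sigma^s$ is an iterated torsor under vector bundle stacks. It changes the direct image by a shift and twist $(-m)[-2m]$.

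The stack $\fM_\sigma^s$ is a $Z(L)$-gerbe over a separated Deligne--Mumford stack $\mathcal S$. The flag at $p_1$ gives a map to $BT$, so Leray--Hirsch applies to this gerbe. The obstruction space of a stable object is dual to the centre of $\mathfrak l$, and the obstruction is the equation of $A_\sigma$. Thus $\mathcal S\to A_\sigma$ is smooth.

Scaling the connection acts on $A_\sigma$ with weight one. On $\mathcal S$, limits at $0$ exist by semistable reduction \cite{AHH23}. The points with a limit at $\infty$ form the nilpotent cone, which is proper \cite{Fal93}. So $\mathcal S$ is semiprojective. Its compactification by the scaling action \cite[\S11]{Sim97} is smooth and proper over $A_\sigma$, as is the boundary. It follows that the cohomology of the fibres is constant, and it is pure by \cite[Appendix B]{HLRV11}.

Each stratum therefore contributes a pure constant complex of weight zero on $A_\sigma$. Extensions between pure complexes of the same weight split. Adding the strata one at a time proves the proposition.
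\end{proof}

\subsection{The Riemann--Hilbert correspondence}

\begin{lem}\label{l:RH}
There is an isomorphism of analytic complexes $\pi_!\C|_{\lambda=1}\simeq e^*\cF$. It is constructed one puncture at a time. At a puncture where $e(\eta_i)$ is strongly regular, it comes from an isomorphism of stacks.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the analytic stack of germs of logarithmic connections with a Borel reduction preserved by the residue. By the Riemann--Hilbert correspondence and GAGA, $\fM_{\lambda=1}^{\mathrm{an}}=\fB\times_{[G/G]^n}\mathcal C^n$. By base change, it suffices to show that $\mathcal C$ and $[B/B]\times_T\ft$ have the same direct image on $[G/G]\times\ft$.

Fix $\eta^0\in\ft$ and a local coordinate $x$. The algebra
\[
\mathfrak h=\ft\oplus\bigoplus_{\alpha(\eta^0)+k=0}\mathfrak g_\alpha x^k
\]
is identified, by setting $x=1$, with the Lie algebra of $H=C_G(e(\eta^0))^\circ$. It meets the Iwahori subalgebra in a Borel subalgebra $\mathfrak b_H$. If $\xi\in\mathfrak b_H$ has small eigenvalues, then $x\partial_x+\operatorname{ad}(\eta^0+\xi)$ is invertible on the other weight spaces of the Iwahori subalgebra. So the usual reduction to normal form (cf.\ \cite{Boa11}) works in families. It brings a connection with $\eta$ near $\eta^0$ to the form $d+(\eta^0+\xi)\,dx/x$, uniquely up to $B_H$. The monodromy is $e(\eta^0)\exp(-2\pi i\xi)$.

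Thus $\mathcal C$ is locally the Grothendieck--Springer resolution of $\mathfrak h$, modulo $H$. In particular it is smooth, and its map to $[(G\times_{T/W}\ft)/G]$ is proper, small, and an isomorphism over the strongly regular locus. The same holds for $[B/B]\times_T\ft$. So both direct images are the intersection complex.
\end{proof}

\subsubsection{}\label{s:structure}
By Proposition \ref{p:pure} and Lemma \ref{l:RH}, $e^*\cF$ is a direct sum of shifted constant sheaves on components of preimages of walls. This has three consequences.
\begin{enumerate}
\item[(F1)] The perverse cohomology of $\cF$ decomposes by supports:
\[
\bigoplus_i{}^p\!H^i(\cF)[-i]=\bigoplus_{\text{walls }T'}\cV_{T'} .
\]
Here $\cV_{T'}$ is a graded variation of mixed Hodge structure on $T'$. It is of geometric origin, so its monodromy is quasi-unipotent.
\item[(F2)] The perverse filtration of $e^*\cF$ splits. Hence $N$ has a filtration with associated graded
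\[
\bigoplus_{T'}\Ind_{\pi_1(T')}^{\Lambda^n}\big((\cV_{T'})_1\otimes H_c^*(\operatorname{Lie}T')\big).
\]
\item[(F3)] The $!$-direct image of $e^*\cF$ along any non-empty set of factors $\ft$ is a constant complex on the remaining factors.
\end{enumerate}
For (F3), note that a wall surjects onto any $n-1$ factors of $T^n$, with connected fibres. For the same reason, each $N^i$ is finitely generated over any one copy of $\C[\Lambda]$. Also, if one component of a character in the support of $N$ has finite order, then all do.

\subsection{Passing to Higgs bundles}\label{s:transport}
Fix a regular element $h\in\ft_\R$. Suppose $\lambda\in[0,1]$ and $\eta_1\in ih+\ft_\R$. Then $\alpha(\eta_1)\notin\lambda\mathbb Z$ for every root $\alpha$, so the $\lambda$-connection has a canonical reduction to $T$ on the formal disc at $p_1$. Modifying this $T$-bundle by $\gamma\in\Lambda$ defines an action of $\Lambda$ on this part of $\fM$. It covers $\eta_1\mapsto\eta_1+\lambda\gamma$ and changes nothing away from $p_1$. At $\lambda=1$ it is the action by deck transformations. At $\lambda=0$ it is an action on each fibre by \emph{algebraic automorphisms}.

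We compare the two ends by the following observation. Consider an equivariant, locally constant, filtered complex on a contractible $\Lambda$-space. Restricting its derived sections to a contractible invariant subspace is an isomorphism in the filtered derived category of $\C[\Lambda]$-modules.

\section{The Macdonald expansion}\label{s:proof}

\subsection{Weights}\label{s:weights}
Let $\uth=(\theta_1,\dots,\theta_n)$ have finite order, and let $\mathfrak m\subset\C[\Lambda^n]$ be its maximal ideal. The local system $\cL_k$ on $T^n$ with fibre $\C[\Lambda^n]/\mathfrak m^k$ is a twisted logarithm sheaf, hence an admissible variation of mixed Hodge structure. By Artin--Rees, the completion of $N^i$ is
\[
\hN^i_{\uth}=\varprojlim_k H^i_c(T^n,\cF\otimes\cL_k).
\]
This makes it a pro-mixed Hodge structure, using the algebraic structure of $\fX$. Each puncture supplies two morphisms of such structures,
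\begin{equation}\label{eq:ops}
\ft(1)\otimes\hN^i_{\uth}\to\hN^i_{\uth},\qquad \hN^i_{\uth}\to\hN^{i+2}_{\uth}\otimes\ft(1).
\end{equation}
The first is the logarithm of the unipotent part of the action of $\Lambda$. The second is the Chern class of the $T$-torsor defined by the flag.

The degrees are bounded above, and each $\hN^i_{\uth}$ is finitely generated under operators of weight $-2$. So $[\hN_{\uth}]$ is a well-defined element of $K$. It vanishes only if $\hN_{\uth}$ does, since the sign of each term is determined by its power of $w$.

\subsection{Triangularity}

\begin{prop}\label{p:tri}
Let $n\ge3$ and let $\uth$ have finite order, with $\theta_1=\theta$.
\begin{enumerate}
\item[(i)] If $\theta_2\notin W\theta$, then $\hN_{\uth}=0$.
\item[(ii)] Let $E,E'\in\Irr(W_\theta)$ with $E'\not\preceq E$. For all $v_3,\dots,v_n\in W_\theta$, the character $E(v_1)E'(v_2)$ has coefficient zero in
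\[
\det(1-qv_1)\det(t-v_2)\,[\hN_\theta](v_1,\dots,v_n).
\]
\end{enumerate}
The same holds for every ordered pair of punctures.
\end{prop}

The proof occupies the rest of this subsection.

\subsubsection{A spectral sequence}
Let $\fX'\to\fX$ be the $T$-torsor at the second puncture, and let $T^\circ\subset T$ be the strongly regular locus. Let $\cN$ be the $!$-direct image of $\C$ under
\[
\fX'\times_{T^{n-2}}\ft^{n-2}\to T\times T,
\]
restricted to $T\times T^\circ$. The map records $(S_1,S_2)$, and the fibre product uses the other punctures.

The cohomological degree along the torsor filters $\cN$. By (F3), the graded pieces are locally constant. Up to shift their stalks are $N\otimes H_c^{2r-m}(T)=N\otimes\bigwedge^m\ft$.

Triangulate $\ft_\R$ invariantly under $\Lambda\rtimes W$, and let $P_\bullet$ be its chain complex twisted by $\theta$. This is a finite free resolution of the $\C[\Lambda]$-module $\C_\theta$, and it is $W_\theta$-equivariant. Thus $\cL_\theta\simeq e_!\C\otimes_\Lambda P_\bullet$. Combining the two filtrations gives a spectral sequence
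\begin{equation}\label{eq:ss}
\mathsf E_1^p=\bigoplus_{m-j=p}\big(N\otimes\textstyle\bigwedge^m\ft\big)\otimes_\Lambda P_j\ \Longrightarrow\ H_c^*(T\times\{S_2\},\cN\otimes\cL_\theta),
\end{equation}
where $\Lambda$ acts at the first puncture. The differential $d_1$ is the sum of the differential of $P_\bullet$ and the Koszul differential of the Chern class at the second puncture.

As $S_2$ varies, \eqref{eq:ss} is a spectral sequence of $W$-equivariant local systems on $T^\circ$. It has a commuting action of $W_\theta$ from the first puncture. By (F3), the monodromy on $\mathsf E_1$ is the action of the second copy of $\Lambda\rtimes W$.

\subsubsection{Degeneration}\label{s:degen}
We claim that $\mathsf E_2=\mathsf E_\infty$. We may forget the Weyl groups and take $S_2=e(ih)$. The spectral sequence then depends only on the filtered complex of $\C[\Lambda]$-modules attached to the locally constant complex $\cN|_{T\times\{S_2\}}$.

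Consider the part of $\fM$ where $\eta_2=ih$, the residues $\eta_3,\dots,\eta_n$ are arbitrary, and
\[
(\lambda,\eta_1)\in D:=[0,1]\times(ih+\ft_\R).
\]
Take the $T$-torsor at $p_2$ over it, and push forward to $D$. The result is filtered and $\Lambda$-equivariant. It is locally constant by Proposition \ref{p:pure}, because for $n\geq3$ every $A_\sigma$ surjects onto the coordinates $(\lambda,\eta_1,\eta_2)$.

Apply \S\ref{s:transport} to the subspace $\lambda=1$ and to the fixed point $(0,ih)$. By Lemma \ref{l:RH}, this identifies \eqref{eq:ss}, up to an overall shift, with the same spectral sequence for the algebraic stack
\[
\fM_0=\{\lambda=0,\ \eta_1=\eta_2=ih\}\subset\fM .
\]
Now $\Lambda$ acts algebraically on $\fM_0$ and on its torsor. So this is a spectral sequence of (ind-)mixed Hodge structures.

By Proposition \ref{p:pure}, $H_c^i(\fM_0)$ is pure of weight $i$. Hence the term
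\[
\big(H_c^i(\fM_0)\otimes H_c^{2r-m}(T)\big)\otimes_\Lambda P_j
\]
has total degree $i+2r-m-j$ and weight $i+2r-2m$. Degree minus weight is therefore $p$. The differential $d_s$ preserves weight, raises degree by $1$ and raises $p$ by $s$. So $d_s=0$ for $s\geq2$.

The weights of $\fM_0$ are different from those of \S\ref{s:weights}, and we never need to compare the two.

\subsubsection{The limit}
On $\fX'$ the monodromy at the second puncture is exactly $S_2$, and no automorphisms remain. So the limit of \eqref{eq:ss} is the stalk at $S_2^{-1}$ of
\[
\Av(\delta_\theta)*\mathcal K=\bigoplus_E E\otimes(A_{\theta,E}*\mathcal K).
\]
Here $\mathcal K$ is the convolution of the complexes coming from the $g$ commutators and the last $n-2$ punctures. The local system $S_2\mapsto(\cL_\theta)_{S_2^{-1}}$ has deck character $\theta$. By Corollary \ref{c:ideal} and degeneration, every constituent of the $E$-isotypic part of $\mathsf E_2$, as a module for the second $\Lambda\rtimes W$, has the form
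\begin{equation}\label{eq:const}
\Ind_{\Lambda\rtimes W_\theta}^{\Lambda\rtimes W}(\theta\otimes E'),\qquad E'\preceq E .
\end{equation}

\subsubsection{Conclusion of the proof}
The page $\mathsf E_2$ is finite-dimensional in each degree. Since completion is flat, its generalised $\uth$-eigenspace is computed by replacing $N$ with $\hN_{\uth}$ in $\mathsf E_1$. After completion we may replace $P_\bullet$, equivariantly, by the Koszul resolution. We obtain the Koszul complex
\[
\hN_{\uth}\otimes\textstyle\bigwedge^\bullet\ft\otimes\bigwedge^\bullet\ft
\]
of the first operator in \eqref{eq:ops} at the first puncture and the second operator at the second puncture.

By \eqref{eq:const}, this complex is acyclic in case (i), and its $E\boxtimes E'$-isotypic part is acyclic in case (ii). Morphisms of mixed Hodge structures are strict, so acyclicity persists after passing to weight-graded pieces. The two operators are then homogeneous, of bidegrees $q$ and $t$. The bigraded Euler characteristic is
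\[
\det(1-qv_1)\det(1-t^{-1}v_2)\,[\hN_{\uth}],
\]
where in case (i) we take all $v_i=1$. Both assertions follow. \qed

\subsection{Removing a puncture}
Here we indicate the number of punctures by a subscript.

\begin{lem}\label{l:unit}
For all $n\ge1$ and $\uth$ of finite order, $\hN_{\uth}=0$ unless the $\theta_i$ are $W$-conjugate. The average of $\Omega^{g,n+1}_{G,\theta}$ over the last variable is $\Omega^{g,n}_{G,\theta}$.
\end{lem}

\begin{proof}
By (F3), the direct image of $e^*\cF_{n+1}$ on the last factor $\ft$ is constant. So the Gysin map at $0$ is an isomorphism
\[
H^*_c(\ft^n\times\{0\},e^*\cF_{n+1})(-r)[-2r]\ \simeq\ N_{n+1}.
\]
Take sign-isotypic parts for the last copy of $W$. By \S\ref{s:springer} we get
\begin{equation}\label{eq:unit}
N_n(-r-\nu)[-2r-2\nu]\simeq\Hom_W(\sgn,N_{n+1}).
\end{equation}
This holds already for the underlying complexes. The first assertion is Proposition \ref{p:tri}(i) for $n\ge3$, and follows from \eqref{eq:unit} for $n=2$.

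Now complete \eqref{eq:unit} at $(\theta,\dots,\theta)$ in the first $n$ variables. The completion of $N_{n+1}$ is a direct sum over $\theta_{n+1}\in W\theta$. By Frobenius reciprocity, the right side becomes $\Hom_{W_\theta}(\sgn,\hN_{n+1,\theta})$. The isomorphism respects weights. Indeed, it is the limit of Gysin maps at $1\in T$, and the unit $\C\to(\cL_k)_1$ is a morphism of Hodge structures. Finally, $t^{r+\nu}=w^{\dim G+r}$ is the ratio of the two normalising factors.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

\subsubsection{Parts (a) and (b)}
Let $n\ge3$ and write $\Omega=\Omega^{g,n}_{G,\theta}$. The twist by $\sgn$ reverses $\preceq$. So Proposition \ref{p:tri}(ii) says that, in any two of the variables,
\[
\langle\Omega,\,b_E\otimes a_{E'}\rangle=0\qquad\text{unless }E\preceq E'.
\]
The space $R_c$ lies in the span of the $b_E$ with $E\ge c$, and $R_{c'}$ lies in the span of the $a_{E'}$ with $E'\le c'$. Hence $\Omega$ is orthogonal to $R_c\otimes R_{c'}$ when $c>c'$. Exchanging the two punctures gives the same conclusion when $c<c'$. This holds for every pair of punctures, so Lemma \ref{l:linear} gives (a) for $n\geq3$. Lemma \ref{l:unit} then gives (a) for $n\le2$, and (b) for all $n$.

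\subsubsection{Part (c)}
If $|c|=1$, then $\Omega_c^{g,n}$ is a multiple of $\tH_c^{\otimes n}$. By (b), the coefficient is independent of $n$. For $g=0$ we compute it on the disc.

When $(g,n)=(0,1)$, the stack $\fX$ is $BB$, lying over $1\in T$. Thus
\[
N=\C[\Lambda]\otimes H_c^*(BG)\otimes H^*(G/B).
\]
After completion, the three factors have characters
\[
\frac1{\det(1-qv)},\qquad\frac{t^{-\nu}}{\prod(t^{d_j}-1)},\qquad\frac{\prod(1-t^{d_j})}{\det(1-tv)} .
\]
Since $\det(1-tv)=(-1)^r\sgn(v)\det(t-v)$, we find
\[
\Omega^{0,1}_{G,\theta}(v)=\frac1{\det(1-qv)\det(t-v)} .
\]
Pairing with this function is averaging. Pairing it with $\tH_c$ gives $\cH_c^0\langle\tH_c,\tH_c\rangle=1$.

\subsubsection{Part (d)}
The argument of \S\ref{s:degen}, without the torsor, shows that for $n=3$ the spectral sequence starting from $H_j(\Lambda,N)$ degenerates. By \eqref{eq:unit}, the one for $n=1$ is a direct summand of it.

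Take $n=1$, so that $\fB=[G^{2g}/G]$. Passing to $W$-invariants gives a degenerate spectral sequence
\[
H_j(\Lambda\rtimes W,N^i)\Longrightarrow H_c^{i-j}(\fX)^W=H_c^{i-j}(\fB).
\]
Let $V\subset\fB$ be the open set where the boundary eigenvalues lie in a small $W$-stable ball about $1$. The image of the edge map $N\to H_c^*(\fB)$ contains the image of $H_c^*(V)$.

The map $H_c^*(V)\to H_c^*(\fB)$ is dual to the restriction $H^*(\fB)\to H^*(V)$. This restriction is injective. Indeed, $[T^{2g}/T]$ maps to $V$, and $H_G^*(G^{2g})$ is free over $H^*(BG)$, so it injects into $H^*_T(T^{2g})$ by localisation. Hence the edge map is onto, and the groups with $j>0$ vanish.

Taking the Euler characteristic of the Koszul complex, we obtain
\[
\langle\Omega^{g,1}_{G,1},b_{\sgn}\rangle=w^{-(2g-1)\dim G-r}\,[H_c^*(BG)]\,[H_c^*(G)]^{2g}.
\]
The function $b_{\sgn}$ spans $R_{\sgn}$, and $[H_c^*(G)]=w^{\dim G}\prod(w^{2d_j-1}-z)$. Therefore
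\[
\cH^g_{\sgn}=\cH^0_{\sgn}\prod_j(z-w^{2d_j-1})^{2g}.
\]
Part (c) and the norm \eqref{eq:extreme} below complete the proof. \qed

\section{Return to generic character varieties}\label{s:X}
We now assume $2g+n\ge3$.

\subsection{The contribution of a wall}
Every wall is $T_{L,u}$ with $u_1=1$. It then determines $L$ and the cosets $W_Lu_2,\dots,W_Lu_n$. By equivariance, it is enough to describe $\cV_{T'}$ when $u=1$.

\begin{prop}\label{p:wall}
Let $T'=T_{L,1}$ and $m=(2g-2+n)(\dim G-\dim L)/2$. Over a dense open subset of $T'$, there is an isomorphism of variations of mixed Hodge structure
\[
\cV_{T'}\simeq H_c^*(X_L)\otimes H_c^*(BZ(L))\otimes H_c^*(\mathbb A^m),
\]
equivariant for $1\times W_L^{n-1}$.
\end{prop}

\begin{proof}
Let $O\subset T^n$ be the open set of strongly regular tuples which lie only on walls containing $T'$. Over $O$ we normalise the first monodromy to be $S_1$. For a parabolic $P=LU$, let $\fX_P\subset\fX|_O$ be the closed substack where all generators lie in $P$ and each $c_i$ is $P$-conjugate to $S_i$. It lies over $T'$ and is stable under $1\times W_L^{n-1}$.

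The $P$-class of $S_i$ is the product of its $L$-class with $U$. So the defining relation can be solved for the $U$-part of $c_n$. A fibre of $\fX_P$ is therefore $[(Y_L\times U^{2g+n-1})/P]$, where $Y_L$ is the representation variety for $L$. The stack $[Y_L/L]$ is a $Z(L)$-gerbe over a Deligne--Mumford stack with coarse space $X_L$ \cite[\S3]{GKNW}. By Leray--Hirsch, the fibres of $\fX_P$ have the cohomology displayed in the proposition.

Pick $S^0\in O\cap T'$ and a lift $\eta^0$. Near $\eta^0$, Lemma \ref{l:RH} identifies $\fX$ with $\fM_{\lambda=1}$. By the residue theorem, the reductions defining the various $\fX_P$ all have the same parabolic degree. By genericity of the weights, this degree is strictly dominant for exactly one $P$ with Levi factor $L$. Fix that $P$.

The $L$-parts of points of $\fX_P$ are irreducible, hence stable. So near $\eta^0$, the substack $\fX_P$ is the union of the Harder--Narasimhan strata supported on $T'$. The remaining strata contribute constant complexes on strictly larger walls. Restriction to $\fX_P$ is thus a morphism of Hodge complexes which is an isomorphism on the part supported on $T'$, near $S^0$. By constructibility, the same holds on a Zariski open subset.
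\end{proof}

For $L=G$, this shows that $H_c^*(X)$ extends to a local system on $T_G$, as stated in \S\ref{s:results}. It also shows that $\HH(X)$ is independent of $S$.

\subsection{Only isolated characters occur}
The next argument follows Ng\^o's description of the symmetries of Hitchin fibres \cite{Ngo10}.

\begin{lem}\label{l:isolated}
If $H_c^*(X)_\theta\ne0$, then $\theta$ is isolated.
\end{lem}

\begin{proof}
Choose regular $h_1,\dots,h_n\in\ft_\R$ such that $\sum u_j(h_j)\in[\mathfrak l,\mathfrak l]$ holds exactly when $L=G$. Apply \S\ref{s:transport} to the action of the coroot lattice at $p_1$, with $\operatorname{Im}\eta_j=h_j$ and bundles of rational degree zero. Only strata with $L=G$ occur here. It follows that the restriction of $\theta$ to the coroot lattice occurs in the cohomology of the stack of Higgs bundles with residues $ih_j$. By the Leray spectral sequence, it occurs in the cohomology of some Hitchin fibre.

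Let $\tilde p$ be the point of its cameral curve given by $ih_1$. Consider the component through $\tilde p$ of the \'etale part of that curve, and let $W'\subset W$ be its stabiliser. We can modify by $\gamma\in\Lambda$ at any point of this component. Moving the point from $\tilde p$ to its $W'$-translates shows that $\gamma$ and $v\gamma$ induce the same map on the cohomology of the fibre, for all $v\in W'$. Hence $\theta(\gamma-v\gamma)=1$, that is, $W'\subset W_\theta$.

Suppose $W'\subset W_L$. Then the tautological $\ft$-valued form on the component descends, modulo $[\mathfrak l,\mathfrak l]$, to a logarithmic form on $C$. The residue theorem gives $\sum u_j(h_j)\in[\mathfrak l,\mathfrak l]$ for some $u$. So $L=G$.
\end{proof}

\subsection{Proof of Theorem \ref{t:X}}
The characters of $\pi_1(T_G)$ are tuples $\uth$ modulo the diagonal $Z(\check G)^\circ$. By (F1), (F2) and Lemma \ref{l:unit}, those occurring in $H_c^*(X)$ have finite order and $W$-conjugate components. The group $W^n$ permutes their eigenspaces. Together with Lemma \ref{l:isolated}, this gives the first formula.

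For the second, complete (F2) at $(\theta,\dots,\theta)$. Apply Lemma \ref{l:unit} to $L$, whose centre is connected. It shows that $T_{L,u}$ contributes only if $u_i\theta\in W_L\theta$ for all $i$. For fixed $L$, these walls form one orbit under $W_\theta^{n-1}$, and $T'=T_{L,1}$ has stabiliser $W_{L,\theta}^{n-1}$.

The Gysin map at $1$ identifies the contribution of $T'$ with the tensor product of three factors: the $\theta$-part of $(\cV_{T'})_1$, the line $H_c^*(\operatorname{Lie}T')$, and the completed symmetric algebra of $H_1(T^n/T')$. The stabiliser acts trivially on the last two. Put $k=\dim Z(L)$. By Proposition \ref{p:wall}, the character of this contribution is
\[
[H_c^*(X_L)_\theta]\cdot\frac{t^{m}}{(t-1)^{k}}\cdot t^{\,nr-k}\cdot\frac1{(1-q)^{k}} .
\]
Let $d_L=(2g-2+n)\dim L+2k-nr$. Then $d_L+2m+2(nr-k)=(2g-2+n)\dim G+nr$, so
\begin{equation}\label{eq:HN}
\boxed{\ \Omega_{G,\theta}^{g,n}(1,-)=\sum_L\mathsf M^{-\dim Z(L)}\Ind_{W_{L,\theta}^{n-1}}^{W_\theta^{n-1}}\HH_\theta(X_L)(1,-).\ }
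\end{equation}
The same identity holds with any Levi subgroup in place of $G$. Induce all these identities to $W_\theta^{n-1}$ and apply M\"obius inversion. \qed

\subsection{Proof of Corollary \ref{c:A}}
In type $A$, isolated elements are central and families have one element. So the formula follows from Theorems \ref{t:main}(c) and \ref{t:X}.

For $\GL_N$, the known norm of $\tH_\lambda$ \cite{Hai03} is a product over the boxes of $\lambda$, in terms of arms $a$ and legs $l$:
\[
\langle\tH_\lambda,\tH_\lambda\rangle=\prod(q^{a+1}-t^{l})(q^{a}-t^{l+1}).
\]
This is $1/\cH_\lambda^0$ in \eqref{eq:HLRV}. For regular classes, the conjecture extracts the coefficient of $\prod_ip_1(\mathbf x_i)^N/N!$ from $\mathsf M$ times the plethystic logarithm. On that coefficient the plethystic logarithm agrees with the ordinary one. Its expansion over set partitions is our sum over $L$. \qed

\section{Examples}\label{s:ex}

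\subsection{The two extreme families}
Let $\theta=1$. Then
\[
\tH_{1}(v)=\frac{\prod(1-q^{d_j})}{\det(1-qv)},\qquad\tH_{\sgn}(v)=\frac{\prod(1-t^{d_j})}{\det(1-tv)} .
\]
Solomon's formula for invariant differential forms gives
\begin{equation}\label{eq:extreme}
\langle\tH_1,\tH_1\rangle=\prod_j(q^{d_j}-1)(q^{d_j-1}-t),\qquad
\langle\tH_{\sgn},\tH_{\sgn}\rangle=\prod_j(t^{d_j}-1)(t^{d_j-1}-q).
\end{equation}

\subsection{The group $\mathrm{PGL}_2$ in genus $0$}
Corollary \ref{c:A} reads
\[
\tfrac12\HH(X)=\frac{(1+q)^n}{(q^2-1)(q-t)}+\frac{(1+t)^n}{(t^2-1)(t-q)}-\frac{2^{n-1}}{(1-q)(t-1)} .
\]
This equals $1$ for $n=3$. For $n=4$ it equals $q+t+4$, the value for an affine cubic surface.

\subsection{An identity for every group}
Each one-element family gives an exact linear relation among equivariant mixed Hodge numbers in genus zero. For the trivial character, pair \eqref{eq:HN} with $a_1$ in the second variable. Writing $P_W$ for the Poincar\'e polynomial of $W$, we get
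\[
\sum_L\frac{(|W|/|W_L|)^{n-2}}{\mathsf M^{\dim Z(L)}\,|W_L|}\sum_{v\in W_L}\det(t-v)\,\HH_1(X_L)(1,v,1,\dots,1)=\frac{P_W(q)^{n-2}}{(1-q)^r}.
\]
In particular, the left side is independent of $t$.

Take $G=\mathrm{SO}_5$ and $n=3$. The torus contributes $8/(q-1)^2$, and the four Levi subgroups of semisimple rank one together contribute $16/(q-1)$. These cancel the pole of the right side, leaving
\[
\frac18\sum_{v\in W}\det(t-v)\,\HH_1(X)(1,v,1)=q^2+4q+9 .
\]

\subsection{Exceptional groups}
The table shows how many genus zero terms of $\Omega_{G,1}$ are evaluated by Theorem \ref{t:main}(c). The data are from \cite[Chapter 4]{Lus84}.
\begin{center}
\begin{tabular}{|l|ccccc|}
\hline
 & $G_2$ & $F_4$ & $E_6$ & $E_7$ & $E_8$\\
\hline
$\dim R=|\Irr(W)|$ & 6 & 25 & 25 & 60 & 112\\
families & 3 & 11 & 17 & 35 & 46\\
one-element families & 2 & 8 & 14 & 24 & 23\\
largest $\dim R_c$ & 4 & 11 & 5 & 5 & 17\\
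\hline
\end{tabular}
\end{center}

\end{document}
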